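\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{\Large The McKay Age Bound for Log Terminal Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every conjugacy class in the regional fundamental group of an $n$-dimensional klt singularity is the monodromy of a divisorial valuation of log discrepancy at most $n$. This extends the age bound of the McKay correspondence from quotient singularities to all klt singularities, and proves Shokurov's bound on minimal log discrepancies in each twisted sector. For a canonical singularity it follows that the order of this group is bounded by the combinatorics of any log resolution. We use a deformation theory of twisted arcs, Frobenius covers of curves, and an induction by the minimal model program.
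\end{abstract}

\section{Introduction}
Let $G$ be a finite group acting on $\C^n$. The McKay correspondence recovers $G$ from the resolutions of $\C^n/G$. In the form given by Ito and Reid \cite{IR} and by Denef and Loeser \cite{DL}, a conjugacy class determines a valuation whose log discrepancy is its age. The ages are at most $n$. This places the twisted sectors of orbifold cohomology \cite{CR} in the degrees where a resolution can have cohomology, and the quantum McKay correspondence \cite{BG} is built on that grading. For the binary dihedral groups, Hu \cite{Hu} proved the quantum correspondence in genus zero, and Brini and Ma \cite{BM} proved it in all genera.

Quotient singularities are not the only ones that carry a finite group. By Braun \cite{Br}, the fundamental group of the smooth locus of any klt germ, called its regional fundamental group, is finite. One may ask whether this group is still visible on a resolution. The universal cover is now singular, so the eigenvalues of an element no longer compute an age. The valuative definition of the age still makes sense, but nothing in it suggests an upper bound. For the identity element, the bound by $n$ is Shokurov's conjecture on minimal log discrepancies, applied to the universal cover. Li and Zhou \cite{LZ} proved that conjecture for isolated Fano cones by means of orbifold curves, and Landi \cite{La} recently proved it in general. It provides one valuation of small log discrepancy, but does not allow a nontrivial monodromy to be prescribed.

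We prove that \emph{every} conjugacy class has age at most $n$ (Theorem \ref{main}). Hence, for a canonical singularity, the number of conjugacy classes is bounded linearly in the number of strata of a log resolution. The Cartier indices are bounded polynomially in the number of its exceptional divisors (Corollary \ref{count}). These are statements about the grading. We do not construct a Gromov--Witten theory for these singularities.

The idea is to degenerate a curve in the smooth locus to a union of $d$ twisted arcs through the singular point. If the genus is small compared with $d$, a dimension count deforms one of these arcs to an arc of log discrepancy at most $n$. We make $d$ large at bounded genus by Mori's Frobenius trick \cite{Mo}. We count dimensions in a variant of Drinfeld's finite-dimensional model of an arc \cite{Dr}. The use of curves of higher genus with positive tangent bundle follows Jovinelly, Lehmann and Riedl \cite{JLR}. Curves are carried along a minimal model program in the work of Z.~Xu \cite{XuZ} and of Chen and Tseng \cite{CT} on rational curves, and our induction has the same shape. We do not use the results of \cite{La}, \cite{XuZ} or \cite{CT}.

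In section 2 we state the results and reduce them to a cyclic group acting on a Gorenstein singularity. In section 3 we define the \emph{defect} of a twisted arc and prove three estimates for it. In section 4 we bound the defect by induction on the exceptional divisors. In section 5 we turn an arc of small defect into a valuation.

\section{Twisted sectors and the McKay correspondence}
\subsection{The age of a conjugacy class}
We follow \cite{KM} for singularities of pairs. Let a finite group $G$ act on a complex affine klt variety $V$ of dimension $n\geq2$. Suppose that the action is free in codimension one and fixes a closed point $v$. Put $X=V/G$ and let $x$ be the image of $v$.

An \emph{integral valuation} is a valuation $w=a\ord_E$, where $E$ is a prime divisor over $X$ and $a\in\Z_{>0}$. Its log discrepancy is $A(w)=aA_X(E)$. An arc which meets $E$ to order $a$ at a general point lifts to some $\gamma\in V(\C[[\tau]])$, where $\tau^m=t$ and $m=|G|$. With $\zeta=e^{2\pi i/m}$ we have $\gamma(\zeta\tau)=g\gamma(\tau)$ for some $g\in G$. The conjugacy class of $g$ is the \emph{monodromy} of $w$. It is the class of the $a$-th power of a small loop around $E$.

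Suppose that $V=\C^n$ and that $g$ has eigenvalues $e^{2\pi i\theta_k}$ with $0<\theta_k\leq1$. The monomial valuation with weights $\theta_k$ is centered at $x$, has monodromy $g$, and has log discrepancy $\sum\theta_k\leq n$. The same bound holds without any linear structure.

\begin{theorem}\label{main}
Every conjugacy class of $G$ is the monodromy of an integral valuation $w$ centered at $x$ with $A(w)\leq n$.
\end{theorem}The bound is attained at a smooth point. By \cite{Br}, every klt germ is \'etale locally of the form $V/G$ with $G$ its regional fundamental group, so the theorem applies to that group.

\begin{corollary}\label{count}
Suppose that $X$ is canonical. Let $Z\to X$ be a resolution whose exceptional divisors $E_1,\dots,E_r$ have simple normal crossings. Let $s_k$ be the number of connected components of their $k$-fold intersections, with $s_0=1$. Then
\[
\#\mathrm{Conj}(G)\leq\sum_{k=0}^n\binom nk s_k,\qquad |G/[G,G]|\leq\binom{n+r}{n}.
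\]
In particular $|G|$ is bounded in terms of $n$ and $\sum s_k$. Moreover every $\Q$-Cartier Weil divisor on $X$ has Cartier index at most $\binom{n+r}{n}$ at each point.
\end{corollary}
\begin{proof}
A valuation given by the theorem satisfies
\[
n\geq A(w)\geq\sum A_X(E_i)w(E_i)\geq\sum w(E_i).
\]
By purity, the induced $G$-cover of $Z$ is \'etale off $\bigcup E_i$. So the monodromy of $w$ is determined by the vector $(w(E_i))$ and the smallest stratum containing the center of $w$. Its image in $G/[G,G]$ is determined by the vector alone. Counting vectors gives the two inequalities. The bound on $|G|$ follows from Landau's theorem that only finitely many finite groups have a given number of conjugacy classes. For the last assertion use the cyclic cover attached to the divisor.
\end{proof}

The singularities $\frac1m(1,1)$ show that the corollary fails if $X$ is only klt.

\subsection{Reduction to a cyclic group}
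Fix $g\in G$. Near $v$, choose a generator of the smallest Cartier multiple of $K_V$ which is an eigenvector of $g$. The associated index one cover $R\to V$ is Gorenstein and klt, and it has one point $o$ over $v$. The element $g$ lifts to an automorphism $\tilde g$ of finite order. The map $R/\langle\tilde g\rangle\to X$ is \'etale in codimension one. Restriction of valuations along it therefore preserves log discrepancies \cite[5.20]{KM}, and it takes monodromy $\tilde g$ to monodromy $g$.

So from now on $V=R$ is Gorenstein, $G=\langle g\rangle$ has order $m$, and $X=R/G$. After shrinking $R$, the canonical sheaf has a semi-invariant generator $\Omega$. By purity, $R\to X$ is \'etale over $X_{\rm sm}$. Choose $0\neq\psi\in\cO(R)$ with $\psi\circ g=\zeta\psi$. Then $\C(R)=\C(X)(\psi)$, and an integral valuation $w$ has monodromy $g$ exactly when
\begin{equation}\label{mono}
w(\psi^m)\equiv1\pmod m.
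\end{equation}

\begin{lemma}\label{exist}
Some integral valuation centered at $x$ has monodromy $g$.
\end{lemma}
\begin{proof}
A Koll\'ar component of $(X,x)$ pulls back to a $G$-invariant Koll\'ar component of $(R,o)$, see \cite{Xu} and \cite{LX}. It is klt log Fano, hence rationally connected \cite{Zh}. Realize it as a smooth divisor on an equivariant resolution of $R$. By the holomorphic Lefschetz formula, $g$ fixes a point of this divisor. Take local coordinates at that point with eigenvalues $\zeta^{k_i}$, $1\leq k_i\leq m$. The monomial valuation with weights $k_i/m$ restricts to the required valuation of $\C(X)$.
\end{proof}

\subsection{Equations}
Choose algebraically independent invariants $u_1,\dots,u_n\in\cO(R)$ and put $J=du_1\wedge\dots\wedge du_n/\Omega\in\cO(R)$. Add semi-invariants $y_1,\dots,y_c$ so as to embed $R$ in $\A^{n+c}$, with ideal $I_R$. Choose semi-invariants $P=(P_1,\dots,P_c)$ in $I_R$ such that $M=\partial P/\partial y$ is generically invertible on $R$. Then $P=0$ defines $R$ at its generic point. Multiplying finitely many semi-invariants and taking an $m$-th power, we find a semi-invariant polynomial $b$ such that
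\[
\Delta=b\det M
\]
has the following properties.
\begin{itemize}
\item $\Delta$ is invariant, it is nonzero on $R$, and $\Delta I_R\subset(P)$.
\item $J^m$ and $\psi^m$ divide $\Delta$ in $\cO(X)$, and $\Delta$ vanishes on $\mathrm{Sing}\,X\cup\{x\}$.
\end{itemize}
Fix a projective log resolution $Z\to X$ of $(X,\dv\Delta)$ which is an isomorphism over $\{\Delta\neq0\}$. We require the fibre over $x$ to be a divisor, and to contain the divisor given by Lemma \ref{exist}.

These data are defined over a finitely generated subring of $\C$ containing $\zeta$ and $1/m$. To work \emph{in large characteristic} means to reduce them at a general closed point of this ring, and then to pass to an algebraically closed field. We may first enlarge the ring so that it defines finitely many further objects.

\section{The defect of a twisted arc}
In this section $K$ is an algebraically closed field which contains $\C$ or has large characteristic. Fix $h\in G$ and let $\mu_m$ act on $\A^{n+c}$ through $\zeta\mapsto h$.

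\subsection{A finite-dimensional model}
Let $B$ be a $K$-variety and let $\Gamma'\to B$ be a flat affine family of reduced curves. Suppose that $\mu_m$ acts on $\Gamma'$ over $B$, freely on a dense open subset of each fibre. Put $\Gamma=\Gamma'/\mu_m$. For an effective Cartier divisor $D\subset\Gamma$ we write $D'\subset\Gamma'$ for its preimage. We write $\cO_{kD}$ for the coordinate ring of the subscheme $kD$.

Fix an integer $e\geq0$. Let $\cD\to B$ be the scheme of triples $(D,u,y)$ such that:
\begin{enumerate}
\item $D$ is a relative effective Cartier divisor on $\Gamma$, finite of degree $e$;
\item $u\in\cO_{3D}^n$ and $y\in\cO_{2D'}^c$ define an equivariant map $2D'\to R$;
\item $\Delta(u,y)$ generates the ideal of $D'$ in $2D'$;
\item $(b\adj(M)P)(u,y)=0$ in $\cO_{3D'}^c$.
\end{enumerate}
The last expression does not depend on the lift of $y$ to $3D'$, because its derivative in $y$ vanishes on $D'$ by (2) and (3). Thus $\cD$ is locally closed in a vector bundle over an open subscheme of $\mathrm{Hilb}^e(\Gamma/B)$. In particular it is of finite type.

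Take $B=\Spec K$, and let $\widehat\cO$ and $\widehat\cO'$ be the completed coordinate rings along $D$ and $D'$. A \emph{solution along $D$} is an equivariant map $f:\Spec\widehat\cO'\to R$ with $\dv\Delta(f)=D'$. It truncates to a point of $\cD$.

\begin{lemma}\label{newton}
Let $(D,u,y)\in\cD(K)$. For each lift $\hat u\in\widehat\cO^n$ of $u$ there is a unique solution $(\hat u,\hat y)$ with this truncation. For a fixed $\hat u\in\cO(\Gamma)^n$, only finitely many points of $\cD$ satisfy $u=\hat u|_{3D}$.
\end{lemma}
\begin{proof}
Choose an equivariant lift $y_0$ of $y$. The element $\alpha=\Delta(\hat u,y_0)$ is a nonzerodivisor and generates the ideal of $D'$. Put $\hat y=y_0+\alpha^2\eta$. Multiply the equation $P(\hat u,\hat y)=0$ by the injective matrix $(b\adj M)(\hat u,y_0)$ and divide by $\alpha^3$. By (4) it takes the form
\[
\eta=\eta_0+\alpha Q(\eta),
\]
with $Q$ polynomial over $\widehat\cO'$. This has exactly one solution. It is equivariant by uniqueness, and it lies on $R$ because $\Delta I_R\subset(P)$.

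The map $R\to\A^n$ is \'etale where $\Delta\ne0$. Hence the closure of $\{\Delta\neq0\}$ in $\Gamma'\times_{\hat u,\A^n}R$ is a curve or is empty, and $\Delta$ has finitely many zeros on it. On each formal branch of $\Gamma'$, a solution is one of the finitely many branches of this curve through these zeros. This proves the second assertion.
\end{proof}

Let $H\subset\cO(\Gamma)^n$ be a finite-dimensional subspace which surjects onto every $\cO_{3D}^n$, and put
\begin{equation}\label{H}
\cD_H=\{((D,u,y),\hat u)\in\cD\times H:\ \hat u|_{3D}=u\}.
\end{equation}
Then $\cD_H\to\cD$ is an affine bundle of rank $\dim H-3ne$. By the lemma, $\cD_H\to H$ has finite fibres.

For a geometric point $z$ of $\cD$ put $j(z)=\frac1m\,\mathrm{length}\,\cO_D/(J^m)$. The colengths of $J^m$ and $\Delta/J^m$ are upper semicontinuous and their sum is $e$. So $j$ is locally constant on $\cD$, over any base $B$.

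\begin{definition}
If $z$ lies over $\beta\in B$, its \emph{defect} is
\[
\df(z)=3ne-j(z)-\dim_z\cD_\beta\ \in\ \tfrac1m\Z .
\]
\end{definition}

The defect has two basic properties.
\begin{itemize}
\item \emph{Semicontinuity.} It does not increase under specialization, even from one fibre to another. This is Chevalley's theorem on the dimension of fibres.
\item \emph{Additivity.} It is a sum of contributions from the points of $D$, each depending only on the formal germ at that point. Indeed, the deformation functor of $z$ on Artin rings is the product of the local functors.
\end{itemize}

An \emph{$h$-arc} is a map $\gamma\in R(K[[\tau]])$ with $\gamma(\zeta\tau)=h\gamma(\tau)$ and $\Delta(\gamma)\neq0$. It gives a point of $\cD$ for $\Gamma'=\A^1_\tau$, $\Gamma=\A^1_t$ and $e=\ord_t\Delta(\gamma)$. This defines $\df(\gamma)$, and $j(\gamma)=\ord_tJ(\gamma)$. When $h=1$ we have $\gamma\in R(K[[t]])$, and we simply call $\gamma$ an \emph{arc}. At a smooth point of $\Gamma$ over which $\mu_m$ acts freely, the contribution to the defect is that of an arc, whatever $h$ is.

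If $e>0$, let $\cD^\circ\subset\cD$ be the closed subscheme where $0\in D$ and $(u,y)(0)=\gamma(0)$. Using $\cD^\circ$ in place of $\cD$ defines the \emph{pointed defect} $\df^\circ(\gamma)\geq\df(\gamma)$.

We will use the following construction. Let $\Lambda$ be a power series ring over $K$, and let $\tilde\gamma\in R(\Lambda[[t]])$ deform an arc $\gamma$. By Weierstrass preparation, $\Delta(\tilde\gamma)$ is a unit times a monic polynomial $W$ of degree $e$, and $\Lambda[[t]]/(W^k)=\Lambda[t]/(W^k)$. So $\tilde\gamma$ defines a map $\Spec\Lambda\to\cD$. Its geometric generic point is the truncation of the arcs obtained by expanding $\tilde\gamma$ at the roots of $W$.

\subsection{Three estimates}
\begin{lemma}\label{smooth}
An arc centered at a smooth point of $R$ has defect at most $0$.
\end{lemma}
\begin{proof}
In local coordinates on $R$, add to $\gamma$ a universal $n$-tuple of polynomials of degree less than $3e$. This gives a map $\Spec\Lambda\to\cD$. A tangent vector $\xi\in\gamma^*T_R/t^{3e}$ maps to zero only if it leaves $D$ fixed and $du(\xi)\equiv0\pmod{t^{3e}}$. The determinant of $du$ has order $j(\gamma)$, so the tangent map has rank at least $3ne-j(\gamma)$. Hence $\cD$ contains a smooth formal subscheme of that dimension through the point.
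\end{proof}

Let $E$ be a prime divisor over $X$ with $\ord_E\Delta>0$, and let $a$ be a positive multiple of $m$. An arc of order $a$ along $E$ at a general point lifts to an arc on $R$. Its lifts are permuted by $G$, so they have the same defect. This defect is a constructible function of a jet of bounded order, and these jets form an irreducible variety. We denote the general value by $\delta(E,a)$. By constructibility, for fixed $E$ and $a$ this value is the same over $\C$ and in large characteristic.

\begin{lemma}\label{split}
Let $Y\to X$ be a birational morphism, not necessarily proper, with $Y$ smooth. Suppose that $E$ is a smooth divisor on $Y$ and that $Y\setminus E$ maps into $X_{\rm sm}$. Let $\gamma$ be an arc whose image in $X$ lifts to $Y$ and has order $ka$ along $E$. Then $\df(\gamma)\leq k\,\delta(E,a)$.
\end{lemma}
\begin{proof}
Choose local coordinates $z_1,\dots,z_n$ with $E=\{z_1=0\}$, and write $z_1(\gamma)=t^{ka}\epsilon(t)$. Deform $z_1(\gamma)$ to
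\[
\prod_{i=1}^k(t-t_i)^a\,\bigl(\epsilon(t)+p_1(t)\bigr),
\]
and deform $z_l(\gamma)$ to $z_l(\gamma)+p_l(t)$ for $l\geq2$. Here the $p_l$ are polynomials of large degree. Their coefficients and the $t_i$ are the variables of $\Lambda$.

The divisor of $\psi^m$ on $Y$ is divisible by $m$ away from $E$, and $m$ divides $a$. So the pullback of $\psi^m$ has an $m$-th root in the normal ring $\Lambda[[t]]$, and the family lifts to a deformation of $\gamma$ on $R$. At the generic point we get $k$ generic arcs of order $a$ along $E$, at the points $t=t_i$. The arcs at the other roots of $W$ are centered in $R_{\rm sm}$. Now apply semicontinuity, additivity and Lemma \ref{smooth}.
\end{proof}

\begin{lemma}\label{branch}
Let $\Gamma'$ be a curve whose normalization consists of $d$ copies of $\A^1_\tau$ with the standard action of $\mu_m$, all the origins lying over one point $0$. Let $z\in\cD$ be the truncation of a solution along a nonzero divisor supported at $0$. Let $\gamma_1,\dots,\gamma_d$ be the $h$-arcs given by its branches. If $\widetilde\Gamma$ is the normalization of $\Gamma$ and $\ell=\dim\cO(\widetilde\Gamma)/\cO(\Gamma)$, then
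\[
\sum_{i=1}^d\df^\circ(\gamma_i)\leq\df(z)+n\ell+(n+c+1).
\]
\end{lemma}
\begin{proof}
Impose on $\cD$ the condition $0\in D$, which is locally one equation. Then fix the value $(u,y)(0)$, which takes $n+c$ equations. The resulting subscheme satisfies $\dim_z\cD^\circ\geq\dim_z\cD-(n+c+1)$.

Pullback to the normalization preserves $e$ and $j$. It maps $\cD^\circ$ to the scheme $\widetilde\cD^\circ$ for $\widetilde\Gamma$, pointed at all $d$ origins. Let $\tilde z$ be the image of $z$. Choose a large finite-dimensional subspace $\widetilde H\subset\cO(\widetilde\Gamma)^n$ and put $H=\widetilde H\cap\cO(\Gamma)^n$. In the notation of \eqref{H}, the map $\cD^\circ_H\to\widetilde\cD^\circ_{\widetilde H}$ has finite fibres, because $\cD^\circ_H\to H$ does. Therefore
\[
\dim_z\cD^\circ\leq\dim_{\tilde z}\widetilde\cD^\circ+\dim\widetilde H/H\leq\dim_{\tilde z}\widetilde\cD^\circ+n\ell .
\]
The completion of $\widetilde\cD^\circ$ at $\tilde z$ is the product of the pointed models of the $\gamma_i$. The inequality follows.
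\end{proof}

\section{Induction by the minimal model program}
Let $E_Z$ be the reduced exceptional divisor of $Z\to X$. Since $X$ is klt, $K_Z+E_Z$ is $\Q$-linearly equivalent over $X$ to an effective divisor whose support is exactly $E_Z$. By \cite[Theorems 1.8 and 3.4]{Bi}, a $(K_Z+E_Z)$-minimal model program over $X$ with ample scaling terminates and contracts every component of $E_Z$. Number the components $E_1,\dots,E_r$ in the order in which they are contracted.

\subsection{Curves on a contracted divisor}
Fix $i$, and let $Y$ be the model from which $S=E_i$ is contracted. The pair $(Y,E)$, with $E=\sum_{k\geq i}E_k$, is $\Q$-factorial and dlt. Both $-(K_Y+E)$ and $-S$ are ample on the fibres of the contraction.

At a codimension one point of $S$ there are two possibilities \cite[4.15]{KM}. Either $(Y,E)$ has simple normal crossings, or $S$ is the only component of $E$ and the pair is transversally $(\A^2,\A^1\times0)/\mu_l$, with $\mu_l$ acting freely off the origin. Hence there is an open set $Y^\circ\subset Y$ with the following properties.
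\begin{itemize}
\item $S\setminus Y^\circ$ has codimension at least two in $S$.
\item $Y^\circ$ is the coarse space of a smooth Deligne--Mumford stack $\cY$, on which $E$ has simple normal crossings. The stabilizers are trivial outside a proper closed subset of $S$ which is disjoint from the other $E_k$.
\item The $E_k$ with $k>i$ are pairwise disjoint on $Y^\circ$, and $Y^\circ\setminus E$ maps into $X_{\rm sm}$.
\end{itemize}
Let $\cS\subset\cY$ be the divisor lying over $S$.

\begin{lemma}\label{curve}
There are a smooth connected projective curve $C$ and a map $f:C\to\cS$, meeting any prescribed dense open subset, such that $C$ is contracted in $X$, $\deg f^*\cO(-\cS)>0$, and $f^*T_\cY(-\log E)$ is nef.
\end{lemma}
\begin{proof}
Let $T$ be a connected component of a general fibre of the contraction of $S$. Adjunction gives a dlt pair $(T,B_T)$ with $-(K_T+B_T)$ ample. In codimension one, the corresponding fibre $\mathcal T$ of $\cS$ is the root stack given by the coefficients $1-1/l$ of $B_T$. The coefficients equal to $1$ come from $E-S$.

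We use the following theorem of Ou \cite[Section 4]{Ou}: if a projective $\Q$-factorial lc pair has nef anti-log-canonical class, then its orbifold tangent sheaf is generically nef on any adapted Kawamata cover. Apply it to a small $\Q$-factorialization of $(T,B_T)$. In codimension one the cover maps to $\mathcal T$, and the orbifold tangent sheaf is the pullback of $T_{\mathcal T}(-\log\lfloor B_T\rfloor)$. By the Mehta--Ramanathan theorem \cite{MR}, this bundle is nef on a general complete intersection curve $C$ of high degree in the cover. If $\dim T=1$, we take the cover itself.

The curve $C$ avoids any given subset of codimension two, so it maps to $\mathcal T$. The bundle $f^*T_\cY(-\log E)$ is an iterated extension of the nef bundle above and trivial bundles. These come from the logarithmic normal direction of $\cS$ and from the base of the fibration. So it is nef. The other assertions hold because $C$ is a general curve in a general fibre.
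\end{proof}

\subsection{Cones over Frobenius covers}
\begin{theorem}\label{defect}
Let $1\leq i\leq r$ and $a\in\Z_{>0}$.
\begin{enumerate}
\item If $m$ divides $a$, then $\delta(E_i,a)\leq n$.
\item If $a\ord_{E_i}$ is centered at $x$ and has monodromy $g$, then in large characteristic there is a $g$-arc $\gamma$ centered at $o$ with $\df^\circ(\gamma)\leq n$.
\end{enumerate}
\end{theorem}
\begin{proof}
We argue by descending induction on $i$, so we assume (1) for all $k>i$. Put $h=1$ in case (1) and $h=g$ in case (2). Call an arc of order $a$ along $S$ \emph{general} if its center is a non-stacky point lying on no other component of $\dv\Delta$. In case (1) we also require its jet to lie in a fixed dense open set on which the defect is $\delta(S,a)$.

\medskip\noindent\emph{Step 1: the curve.}
Choose $f:C\to\cS$ as in Lemma \ref{curve}, passing through the center of a general arc. The ratio
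\[
\rho=\frac{\deg f^*(E-\cS)}{\deg f^*\cO(-\cS)}\geq0
\]
is unchanged by finite covers of $C$. Choose a positive multiple $a_1$ of $m$ such that
\begin{equation}\label{small}
n\rho a/a_1<1/m.
\end{equation}
After a finite cover, all the multiplicities of $f^*E_k$, $k>i$, are divisible by $a_1$, and $f^*\cO(-\cS)\cong L^{ma}$ for an ample line bundle $L$. Put $N=L^m$ and $\mathcal V=f^*T_\cY(-\log E)$. The bundle $\mathcal V\otimes N$ is ample.

Now pass to a field $K$ of large characteristic $p$. The bundle $\mathcal V\otimes N$ stays ample, and the numbers $\delta(E_k,a_1)\leq n$ are unchanged. In case (1), so is the defect of a general arc. Replace $C$ by its Frobenius cover of degree $q$, a large power of $p$, and pull back all the data. The genus is unchanged and $\deg N$ is multiplied by $q$. An ample bundle on a curve is $p$-ample \cite[Proposition 7.3]{Ha}. So for large $q$, the bundle $\mathcal V\otimes N$ is a quotient of a direct sum of line bundles of degree at least twice the genus. Thus
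\begin{equation}\label{vanish}
H^1(C,\mathcal V\otimes N^k(-z))=0\qquad(k\geq1,\ z\in C).
\end{equation}

\medskip\noindent\emph{Step 2: a surface along the curve.}
Let $\pi:\widetilde\Sigma=\Spec_C\bigoplus_{k\geq0}N^k\to C$, and identify $C$ with the zero section. We extend $f$ to a map $\varphi$ from the formal completion of $\widetilde\Sigma$ along $C$ to $\cY$, such that
\begin{equation}\label{pull}
\varphi^*\cS=aC,\qquad\varphi^*E_k=\pi^*f^*E_k\quad(k>i).
\end{equation}
The components of $E$ define a smooth morphism $\cY\to[\A^1/\mathbb G_m]^{r-i+1}$, with relative tangent bundle $T_\cY(-\log E)$. The right sides of \eqref{pull} define a map from $\widetilde\Sigma$ to the same stack. The isomorphism $f^*\cO(-\cS)\cong N^a$ makes $f$ a lift of this map along $C$.

The obstruction to extending a lift from $kC$ to $(k+1)C$ lies in $H^1(\mathcal V\otimes N^k)=0$. The extensions form a torsor under $H^0(\mathcal V\otimes N^k)$, which surjects onto each fibre of $\mathcal V\otimes N^k$ by \eqref{vanish}. So $\varphi$ exists, and we can prescribe its restriction to one fibre of $\pi$, up to rescaling the parameter. We make this restriction a general arc. Then $\varphi$ restricts to a general arc on all but finitely many fibres.

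Let $\Sigma=\Spec\bigoplus H^0(N^k)$, and let $\widehat\Sigma$ be the spectrum of its completed local ring at the vertex. By Grothendieck's existence theorem, $\varphi$ induces a morphism $\widetilde\Sigma\times_\Sigma\widehat\Sigma\to Y^\circ$. As $X$ is affine, it also induces $\widehat\Sigma\to X$.

\medskip\noindent\emph{Step 3: lifting to $R$.}
Define $\widetilde\Sigma'$, $\Sigma'$ and $\widehat\Sigma'$ in the same way, with $L$ in place of $N$. The group $\mu_m$ acts through the grading, and $\Sigma'/\mu_m=\Sigma$. The divisor of $\psi^m$ on $\cY$ is divisible by $m$ away from $E$. By \eqref{pull}, its pullback to the regular surface $\widetilde\Sigma'\times_{\Sigma'}\widehat\Sigma'$ is divisible by $m$. So extracting an $m$-th root of $\psi^m$ gives a finite \'etale cover of this surface. The surface is proper over a complete local ring, so the cover is pulled back from $C$.

Replace $C$ by a connected component of this cover, and pull back all the data. The genus $g_C$ is still bounded independently of $q$. Now $\psi^m$ has an $m$-th root on the normal scheme $\widehat\Sigma'$, and we obtain a lift
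\[
\varphi':\widehat\Sigma'\longrightarrow R.
\]
The root vanishes to order $a\ord_S(\psi^m)$ along the zero section. So $\varphi'$ is equivariant for $\zeta\mapsto h$, by \eqref{mono} in case (2) and because $m\mid a$ in case (1).

\medskip\noindent\emph{Step 4: the degeneration.}
Put $d=\deg N$. Choose $s\in H^0(N)$ with $d$ simple zeros, at points over which $\varphi$ gives general arcs. Consider the family of curves $s:\Sigma'\to\A^1$, with quotient $s:\Sigma\to\A^1$.

Over $s\neq0$, each fibre of $\Sigma$ is identified by $\pi$ with $C\setminus\dv s$, and $\mu_m$ acts freely above it. Over $s=0$, the coordinate ring of the fibre of $\Sigma'$ embeds in $\bigoplus H^0(L^k|_{\dv s})$. So this fibre is reduced, and its normalization consists of $d$ lines. For the fibre of $\Sigma$, the colength in Lemma \ref{branch} is
\[
\ell=\sum_{k\geq0}\dim\mathrm{coker}\bigl(H^0(N^k)\to H^0(N^k|_{\dv s})\bigr)=(d-1)+g_C.
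\]
Here only $k=0$ and $k=1$ contribute, since $H^1(N^k)=0$ for $k\geq1$.

The function $\Delta\circ\varphi$ is nonzero on each branch of the special fibre. Hence its divisor on $\widehat\Sigma$ is finite and flat over $K[[s]]$. It is a relative Cartier divisor on $\Sigma\times_{\A^1}\Spec K[[s]]$. Truncating $\varphi'$ along it gives a morphism $\Spec K[[s]]\to\cD$ over $\A^1$. Let $z_0$ be the image of the closed point and $z_\eta$ the image of the geometric generic point.

By additivity, $\df(z_\eta)$ is a sum of defects of arcs. Their images in $X$ lift to $Y^\circ\setminus S$. Those centered off $E$ contribute at most $0$, by Lemma \ref{smooth}. Each of the others is centered on exactly one $E_k$, $k>i$. By \eqref{pull} it corresponds to a point of $f^*E_k$, and its order along $E_k$ is the multiplicity of that point. These orders are divisible by $a_1$, and their sum is at most $\rho ad$. Semicontinuity, Lemma \ref{split} and the induction hypothesis give
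\[
\df(z_0)\leq\df(z_\eta)\leq n\rho ad/a_1 .
\]

Let $\gamma_1,\dots,\gamma_d$ be the $h$-arcs on the special fibre. By Lemma \ref{branch},
\[
\frac1d\sum_{l=1}^d\df^\circ(\gamma_l)\leq n+\frac{n\rho a}{a_1}+\frac{ng_C+c+1}{d}.
\]
As $q$ grows, $d$ tends to infinity and $g_C$ stays bounded. By \eqref{small}, the right side is eventually less than $n+1/m$. Defects lie in $\frac1m\Z$, so some $\gamma_l$ has $\df^\circ(\gamma_l)\leq n$. In case (2) this is the required arc. In case (1) it is general, so $\delta(S,a)=\df(\gamma_l)\leq n$.
\end{proof}

\section{From defects to valuations}
Write the reduced support of $\dv\Delta$ on $Z$ as $\sum F_l$. Put $A_l=A_X(F_l)>0$ and $j_l=\frac1m\ord_{F_l}(J^m)$. For a vector $\mathbf a=(a_l)$ of nonnegative integers put
\[
A(\mathbf a)=\sum a_lA_l,\qquad j(\mathbf a)=\sum a_lj_l.
\]
Since $\Omega^{\otimes m}$ generates $\cO_X(mK_X)$, the Jacobian divisor of $u:Z\to\A^n$ is $\sum(A_l-1+j_l)F_l$. In particular $A(\mathbf a)+j(\mathbf a)$ is an integer. In large characteristic these divisors, their multiplicities and the pattern of their intersections are unchanged.

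The next lemma is the easy half of the change of variables formula for arcs, cf.\ \cite{DL}.

\begin{lemma}\label{jets}
For large $\nu$, consider the jets modulo $t^\nu$ on $Z$ which have order $a_l$ along each $F_l$. Their image under $u$ has codimension at least $A(\mathbf a)+j(\mathbf a)$ in $(K[t]/t^\nu)^n$.
\end{lemma}
\begin{proof}
These jets form a set of dimension at most $n\nu-\sum a_l$. Along each of them the Jacobian of $u$ has order $\epsilon=\sum a_l(A_l-1+j_l)$, so the kernel of $du$ modulo $t^\epsilon$ has dimension $\epsilon$. In local coordinates, add $t^{\nu-\epsilon}$ times an element of this kernel. If $\nu\geq2\epsilon$ and $\nu-\epsilon>\max a_l$, this changes neither the contact orders nor the image. So every nonempty fibre has dimension at least $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{exist} and Theorem \ref{defect}(2), in large characteristic there is a $g$-arc $\gamma$ centered at $o$ with $\df^\circ(\gamma)\leq n$. Let $\mathcal W$ be a component of largest dimension of its pointed model through $\gamma$. On $\mathcal W$ the function $j$ is constant. Let $H$ be the space of $n$-tuples of polynomials in $t$ of degree less than a sufficiently large bound. By \eqref{H} and Lemma \ref{newton}, the image of $\mathcal W_H$ in $H$ has codimension
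\begin{equation}\label{upper}
3ne-\dim\mathcal W=j+\df^\circ(\gamma)\leq j+n.
\end{equation}

A point of $\mathcal W_H$ determines a solution along a divisor supported at distinct points $t_0=0,t_1,\dots,t_k$. We get a $g$-arc centered at $o$ at $t_0$, and ordinary arcs on $R$ at $t_1,\dots,t_k$. Their images in $X$ lift to $Z$, with nonzero contact vectors $\mathbf a_0,\dots,\mathbf a_k$, and $\sum j(\mathbf a_i)=j$. The orders of $\Delta$ add up to $e$, so there are only finitely many possible lists of vectors.

Fix such a list. The space $H$ surjects onto the jets of the required order at any $k+1$ distinct points, and the points $t_1,\dots,t_k$ move in $k$ dimensions. By Lemma \ref{jets}, the elements of $H$ which give this list have codimension at least
\[
\sum_{i=0}^kA(\mathbf a_i)+j-k.
\]
Comparing with \eqref{upper}, we find a list that occurs and satisfies
\[
A(\mathbf a_0)+\sum_{i=1}^k\bigl(A(\mathbf a_i)-1\bigr)\leq n.
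\]
For $i\geq1$, the number $j(\mathbf a_i)$ is the order of the regular function $J$ along an ordinary arc on $R$, so it is an integer. Then $A(\mathbf a_i)$ is a positive integer. Hence $A(\mathbf a_0)\leq n$.

The divisors $F_l$ in the support of $\mathbf a_0$ have a common point, and one of them lies over $x$. The same is therefore true over $\C$. Let $w$ be the monomial valuation with weights $\mathbf a_0$ at the generic point of a component of their intersection. It is an integral valuation centered at $x$, and $A(w)=A(\mathbf a_0)\leq n$. The divisor of $\psi^m$ is supported on $\sum F_l$. So $w(\psi^m)$ equals the order in $t$ of $\psi^m$ along a $g$-arc, and is therefore congruent to $1$ modulo $m$. By \eqref{mono}, $w$ has monodromy $g$.
\end{proof}

\begin{remark}
If $V$ is smooth and $v$ is an isolated fixed point of $g$, the ages of $g$ and $g^{-1}$ add up to $n$. Our argument bounds each of them by $n$ for singular $V$. It does not decide whether their sum is at most $n$.
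\end{remark}

\end{document}
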